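\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Zoll manifolds with entire Grauert tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propn}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ox}{\overline{X}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\begin{document}
\maketitle
\begin{abstract}
A Riemannian manifold has an entire Grauert tube if its adapted complex
structure exists on the whole tangent bundle. We prove that the only Zoll
manifolds with this property are the compact rank-1 symmetric spaces. This
extends theorems of Burns and Leung for spheres, and of Li and Song for
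complex projective spaces, to all Zoll manifolds, including those of
quaternionic and Cayley type. The proof uses a positive function $u$ which
turns the volume density along every geodesic into a trigonometric
polynomial with real roots.
\end{abstract}
{\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification: 53C22, 53C24,
53C35, 32Q15}}

\section{Introduction}
Lempert and Sz\H{o}ke \cite{LS}, and Guillemin and Stenzel \cite{GS},
showed that the tangent bundle of a closed real analytic Riemannian
manifold $(M,g)$ has a canonical complex structure near the zero section
(see also \cite{Sz}). It is characterized by the requirement that, for each
unit vector $v$ with geodesic $\gamma_v$, the map
$$\psi_v(t+iy):=y\,\gamma_v'(t)\in TM$$
be holomorphic. If this structure exists on all of $TM$, then $(M,g)$ is
said to have an {\em entire Grauert tube}. The compact rank-1 symmetric
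spaces have this property. They are also {\em Zoll manifolds}: all their
geodesics are closed, with the same least period.

Spheres carry many other Zoll metrics, but Burns and Leung proved in
\cite{BL} that only the round ones have an entire Grauert tube. They
compactified $TM$ and recognized the result as a complex quadric. This
raised the question whether {\em every} Zoll manifold with an entire
Grauert tube is symmetric.

Recently Li and Song \cite{LiS} answered the question for manifolds of the
type of $\C P^m$, again by identifying the compactification. As far as we
know, it has remained open for the quaternionic projective spaces in
general and for the Cayley plane. The Blaschke conjecture, which Song
\cite{So} studies by complex geometry and of which a proof appears in
\cite{OA}, does not cover the question, because a Zoll manifold need not be
a Blaschke manifold.

Here we settle the question in all cases, without identifying the
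compactification and without using the rigidity theorems just mentioned.
Our proof resembles the scheme by which Ranjan and Santhanam \cite{RS} generalised
Obata's theorem. They start at an extremum of a function $u$ that is
trigonometric along geodesics, and bound the Jacobi fields from above. The
integrality of a K\"ahler class gives the opposite bound on area, and the
resulting equality determines the Jacobi fields. In \cite{RS} the function
$u$ is part of the hypothesis. Our main observation is that an entire
Grauert tube supplies a function which plays a similar role.

Throughout, $(M,g)$ is a closed connected real analytic Zoll manifold of
dimension $n\geq2$, scaled so that its geodesics have least period $\pi$.
They are allowed to have self-intersections. For $v$ in the unit tangent
bundle $UM$, let $A_v(t)$ be the matrix of normal Jacobi fields along
$\gamma_v$, in a parallel orthonormal frame, with $A_v(0)=0$ and
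$A_v'(0)=Id$. Let
$$0<t_1(v)\leq\cdots\leq t_{k-1}(v)<\pi$$
be the conjugate times in $(0,\pi)$, repeated according to multiplicity,
and put $\lambda_j(v):=\cot t_j(v)$. The number $k-1$ is the Morse index of
$\gamma_v|_{[0,\pi]}$. It does not depend on $v$, since the nullity is
always $n-1$.

\begin{theorem}
Suppose that $(M,g)$ has an entire Grauert tube. Then there is a smooth
function $u>0$ on $M$ such that, for all $v\in UM$ and $t\in\R$,
\begin{equation}\label{density}
\det A_v(t)=\frac{u(\gamma_v(0))}{u(\gamma_v(t))}\,\sin^{n-1}t\,
\prod_{j=1}^{k-1}\bigl(\cos t-\lambda_j(v)\sin t\bigr).
\end{equation}
Moreover $d\log u\,(v)=-\sum_j\lambda_j(v)$.
\end{theorem}

Write $|S^{n-1}|$ for the volume of the unit sphere, and let
$$V(n,k):=|S^{n-1}|\int_0^{\pi/2}\sin^{n-1}t\,\cos^{k-1}t\,dt .$$
For $k=n,2,4,8$ this is the volume of the $n$-dimensional sphere, complex
projective space, quaternionic projective space and Cayley plane of
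diameter $\pi/2$, respectively.

\begin{theorem}
Let $(M,g)$ be as in theorem 1 and simply connected. Then
$\Vol(M)\leq V(n,k)$. If equality holds, then $(M,g)$ is a compact rank-1
symmetric space.
\end{theorem}

\begin{theorem}
Let $(M,g)$ be as in theorem 2. Then $\Vol(M)\geq V(n,k)$.
\end{theorem}

\begin{theorem}[Main theorem]
Every Zoll manifold with an entire Grauert tube is isometric, up to scale,
to one of $S^n$, $\R P^n$, $\C P^m$, $\mathbb{H}P^m$, $\mathbb{O}P^2$ with
its standard metric.
\end{theorem}

Theorem 3 is a form of the weak Blaschke conjecture, which was treated by
Weinstein \cite{W}, Yang \cite{Y} and Reznikov \cite{Re}. (See also
\cite{Mc}.) The use of Morse theory on the loop space for this purpose is
due to Reznikov. These results are often stated for Blaschke manifolds, so
we prove the inequality under our own hypotheses and quote only Weinstein's
integrality theorem.

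\section{Preliminaries}
In this section $(M,g)$ is as in theorem 1. Let $X:=TM$, with complex
structure $I$, and let $\tau:X\to\R$ be the length function. We put
$d^cf:=-df\circ I$. The geodesic flow $\phi_t$ is a free action of
$S^1=\R/\pi\Z$ on $UM$, and we write $G:=UM/S^1$. Let $\alpha$ be the
canonical contact form of $UM$. The hyperplane $\cj_v:=\ker\alpha_v$ is the
space of normal Jacobi fields along $\gamma_v$. All these fields have
period $\pi$.

We use the following facts from \cite[\S5]{LS}. The function $\tau^2$ is
strictly plurisubharmonic, the zero section $M$ is totally real, and
$d^c\tau=-\alpha$ on $X\setminus M=UM\times(0,\infty)$. It follows that
$\ker d\tau\cap\ker\alpha$ is a complex subbundle, on which $I$ is
compatible with the symplectic form $-d\alpha$.

The compactification of $X$ is due to Burns and Leung \cite{BL}. We prove
it in the form that we need. Let $\D$ be the open unit disc, and let $S^1$
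act on $UM\times\D$ by $(v,w)\mapsto(\phi_tv,e^{-2it}w)$. The rule
$$[v,e^{2iz}]=\psi_v(z),\qquad \mathrm{Im}\,z>0,$$
identifies the part $w\neq0$ of $(UM\times\D)/S^1$ with $X\setminus M$.
Gluing gives a closed manifold $\ox=X\cup G$, where $G=\{w=0\}$.

\begin{propn}
\begin{enumerate}
\item The complex structure extends to $\ox$, and $G$ is a complex
hypersurface.
\item The discs $w\mapsto[v,w]$ are holomorphic. At each point $[v,w]$ the
image of $\cj_v$ is a complex complement to the disc, on which $I$ is
compatible with $-d\alpha$.
\item The form $\omega:=dd^c\log\cosh2\tau$ extends to a K\"ahler form on
$\ox$.
\end{enumerate}
\end{propn}
\pf The tangent space at $[v,w]$ is $\cj_v\oplus\C$. For $w\neq0$ the facts
above show that $I=I_{v,w}\oplus i$, with $I_{v,w}$ compatible with
$-d\alpha$.

The derivative of a smooth family of holomorphic maps is a holomorphic
section of the pulled back tangent bundle. Hence the surjection
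$\cj_v\otimes\C\to T^{1,0}X/\C\partial_w$ depends holomorphically on $w$.
So does its kernel, which is the $(0,1)$-space of $I_{v,w}$. Through their
$(0,1)$-spaces, the compatible complex structures form the Siegel disc of
symmetric complex matrices of norm $<1$. In a local symplectic
trivialization of $\cj$ we thus get matrices $Z(v,w)$ with $\|Z\|<1$,
holomorphic in $w\neq0$. They extend holomorphically to $w=0$. Cauchy's
formula on $|w|=\frac12$ shows that the extension is smooth in $(v,w)$ and
that $\|Z(v,0)\|<1$. Therefore $I$ extends smoothly, and it is integrable
by continuity. This proves (1) and (2).

The function $f(\tau)=\log\cosh2\tau$ has $f',f''>0$ for $\tau>0$. So
$\omega=-f'd\alpha+f''d\tau\wedge d^c\tau$ is positive on $X\setminus M$.
It is smooth and positive along $M$, since $f=2\tau^2+O(\tau^4)$ is a
smooth function of $\tau^2$. Finally $|w|=e^{-2\tau}$, so that
$$\omega=-2\,d\alpha+dd^c\log(1+|w|^2).$$
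This form is smooth along $G$, and positive there by (2).\eop

Since $\psi_v(z)=\psi_{-v}(-z)$, the map $\psi_v$ extends to a holomorphic
immersion of the Riemann sphere
$$P:=\C/\pi\Z\ \cup\ \{\pm i\infty\}$$
into $\ox$. For $J\in\cj_v$, differentiating $\psi_v$ with respect to $v$
in the direction $J$ gives a holomorphic section $\hat J$ of
$\psi_v^*T^{1,0}\ox$ over $P$. For real $t$ we have $\hat J(t)=J(t)$, under
the identification $T^{1,0}X|_M=TM\otimes\C$.

\begin{lemma}
Let $J_1,\ldots,J_{n-1}$ be the columns of $A_v$. Then
$\hat J_1,\ldots,\hat J_{n-1}$ give a basis of the normal bundle of
$\psi_v$ at every point of $P\setminus(\R/\pi\Z)$.
\end{lemma}
\pf The $J_i$ span a Lagrangian subspace of $\cj_v$. A Lagrangian subspace
is totally real for every compatible complex structure. Now apply
proposition 1(2) to $v$ and to $-v$.\eop

We will also use the standard fact that $\det A_v$ vanishes at a conjugate
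point to an order equal to the multiplicity. In particular $A_v^{-1}$ has
only simple poles on $\R$.

Now suppose that $M$ is simply connected. By the Bott--Samelson theorem
\cite{Be}, in the form that allows self-intersections \cite{FLS}, $M$ has
the integral cohomology ring of a compact rank-1 symmetric space. That is,
$$H^*(M,\Z)=\Z[x]/(x^{m+1}),$$
where either $m=1$, or $\deg x\in\{2,4\}$, or $\deg x=8$ and $m=2$. Let
$\Lambda$ be the space of $H^1$ loops $S^1\to M$. It contains $M$ as the
set of constant loops.

\begin{lemma}
Let $M$ be simply connected.
\begin{enumerate}
\item We have $\deg x=k$. Hence $k\geq2$ and $n=km$.
\item There are an $S^1$-equivariant Euclidean vector bundle of rank $k-1$
over $UM$, with unit sphere bundle $\Sigma$, and an equivariant map
$F:\Sigma\times[0,1]\to\Lambda$, such that $F(\nu,0)$ is a constant loop
and $F(\nu,1)=\gamma_v$ for $\nu\in\Sigma_v$.
\item The map $(\nu,r,t)\mapsto F(\nu,r)(t)$ induces a map from the join
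$\Sigma_v*S^1=S^k$ to $M$, on which $x$ has the value $\pm1$.
\end{enumerate}
\end{lemma}
\pf The critical set of the energy on $\Lambda$ consists of $M$ and of one
copy of $UM$ for each order of iteration. Since all normal Jacobi fields
are periodic, these critical manifolds are nondegenerate, and the periodic
index equals the index with fixed end points. So the first copy has index
$k-1$ and the others have index at least $(k-1)+(n+k-2)$.

As $M$ is orientable, $\det A_v$ has period $\pi$. The number $n+k-2$ of
its zeros in a period is therefore even, and so at least $2$. Hence the
other critical manifolds have index at least $k+1$. By Morse theory
\cite{K}, the first nonzero group $H_i(\Lambda,M)$ occurs for $i=k-1$, and
it is generated by a negative disc at any $\gamma_v$.

On the other hand, $\Lambda\to M$ is a fibration with a section, whose
fibre is the based loop space $\Omega M$. If $d=\deg x$, the first nonzero
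group is therefore
$$H_{d-1}(\Lambda,M)=H_{d-1}(\Omega M)=\pi_d(M)=H_d(M)=\Z .$$
This isomorphism sends a disc of loops, constant on the boundary, to the
sphere that it sweeps out in $M$. In particular $d=k$, which is (1).

For (2), take the negative bundle of the first critical manifold. A small
displacement of $\gamma_v$ in the direction $\nu\in\Sigma_v$ lowers the
energy. The loops below the first positive critical level retract
equivariantly onto $M$ by the gradient flow \cite{K}. These two
deformations give $F$. The disc formed by $F|_{\Sigma_v\times[0,1]}$
represents the class of the negative disc, and (3) follows.\eop

\section{Proof of theorem 1}
Let $e\in H^2(\ox,\Z)$ be the class dual to $G$. Since $G$ is connected,
the kernel of $H^2(\ox,\R)\to H^2(X,\R)$ is spanned by $e$. The nonzero
class $[\omega]$ lies in this kernel. So does $c_1(\ox)$, because $X$
retracts onto $M$ and $T^{1,0}X|_M$ is the complexification of a real
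bundle. Hence $c_1(\ox)$ is a real multiple of $[\omega]$.

By the $\partial\bar\partial$-lemma, the line bundle $\det T^{1,0}\ox$ has
a smooth Hermitian metric $\|\cdot\|$ whose curvature is a constant
multiple of $\omega$. Thus, for some $c\in\R$, the metric
$(\cosh2\tau)^c\,\|\cdot\|$ is flat on $X$. For $o\in M$ we define
$$u(o):=\|v_1\wedge\cdots\wedge v_n\|,$$
where $v_1,\ldots,v_n$ is any orthonormal basis of $T_oM$.

Fix $v\in UM$, and for $z\in\C$ put
\begin{eqnarray*}
\sigma(z)&:=&\psi_v'(z)\wedge\hat J_1(z)\wedge\cdots\wedge
\hat J_{n-1}(z),\\
Q(z)&:=&\sin^{n-1}z\,\prod_{j=1}^{k-1}(\cos z-\lambda_j(v)\sin z).
\end{eqnarray*}
By lemma 1, the holomorphic section $\sigma$ has no zeros off the real
axis. On the real axis
$$\|\sigma(t)\|=u(\gamma_v(t))\,|\det A_v(t)|.$$
So $\sigma$ and $Q$ have the same zeros with the same orders, and
$\sigma/Q$ is a holomorphic section without zeros. By flatness,
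$$\log\|\sigma(z)/Q(z)\|+c\log\cosh(2\,\mathrm{Im}\,z)$$
is a harmonic function on $\C$. It has period $\pi$. It is also
$O(1+|\mathrm{Im}\,z|)$, because $\sigma$ extends holomorphically to $P$
and so vanishes to finite order at $\pm i\infty$.

A harmonic function of linear growth is affine. Being periodic, this one is
constant on $\R$. Therefore $u(\gamma_v(t))\det A_v(t)$ is a constant
multiple of $Q(t)$. Near $t=0$ we have
$$\det A_v(t)=t^{n-1}\bigl(1+O(t^2)\bigr),\qquad
Q(t)=t^{n-1}\Bigl(1-t\sum_j\lambda_j(v)+O(t^2)\Bigr).$$
The leading terms show that the constant is $u(\gamma_v(0))$. The next
terms give the formula for $d\log u$.\eop

\section{Proof of theorem 2}
Let $o$ be a point of minimum of $u$, and let $v\in U_oM$. Then
$\sum_j\lambda_j(v)=0$ by theorem 1. Since $k\geq2$, this gives
$\lambda_1(v)\geq0$, that is, $t_1(v)\leq\pi/2$.

On $[0,t_1(v)]$ the numbers $\cos t-\lambda_j(v)\sin t$ are nonnegative,
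and their arithmetic mean is $\cos t$. So their product is at most
$\cos^{k-1}t$. By (\ref{density}), on this interval
\begin{equation}\label{bound}
\det A_v(t)\leq\frac{u(o)}{u(\gamma_v(t))}\sin^{n-1}t\,\cos^{k-1}t
\leq\sin^{n-1}t\,\cos^{k-1}t .
\end{equation}
The cut time $\ell(v)$ is at most $t_1(v)$. Hence
$$\Vol(M)=\int_{U_oM}\int_0^{\ell(v)}\det A_v(t)\,dt\,dv\leq V(n,k).$$

Suppose that equality holds. Then $\ell(v)=t_1(v)=\pi/2$ for all
$v\in U_oM$, and both inequalities in (\ref{bound}) are equalities. Thus
all $\lambda_j(v)$ vanish, and $u$ is constant. Every point is now a
minimum of $u$, so the same holds for every $v\in UM$. In other words,
$\pi/2$ is the only conjugate time in $(0,\pi)$ along any geodesic.

Fix $v$ and write $A=A_v$. Let $B$ be the matrix of normal Jacobi fields
with $B(0)=Id$ and $B'(0)=0$. In the normal bundle of $\psi_v$ write
$\hat B=\hat AW$. By lemma 1, $W$ is a meromorphic matrix function on $P$
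with no poles off the real circle. On that circle $W=A^{-1}B$. So its only
poles are simple ones at $0$ and $\pi/2$, and $W(t)=t^{-1}Id+O(t)$.

For a suitable constant matrix $C$, the function
$W(z)-\cot z\,Id+\tan z\,C$ is therefore holomorphic on $P$ and vanishes at
$0$. Hence it is zero. The Wronskian identities $A^TA'=(A')^TA$ and
$A^TB'-(A')^TB=-Id$ now give
$$(A^TA)^{-1}=-W'=\frac{1}{\sin^2t}\,Id+\frac{1}{\cos^2t}\,C .$$
Thus $A^TA$ is an even function of $t$. In normal coordinates, the metric
on $v^\perp$ at the point $tv$ is $t^{-2}A^TA(t)$. So all geodesic
symmetries are local isometries.

Being complete and simply connected, $M$ is a symmetric space. Its rank is
$1$, since a flat of higher dimension contains geodesics that do not
close.\eop

\section{Proof of theorem 3}
Weinstein \cite{W} proved that the volume of a Zoll manifold is an integer
multiple of the volume of the round sphere of the same dimension and
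period. If $m=1$, then $k=n$ and this proves the theorem. From now on
$m\geq2$, so that $k\in\{2,4,8\}$ and $n\geq2k$.

Up to sign, $e|_G$ is the Euler class $[d\alpha/\pi]$ of the circle bundle
$UM\to G$. Also $e$ is a positive multiple of $[\omega]$, since the curves
$\psi_v(P)$ meet $G$ and do not lie in it. Hence, as in \cite{W},
$$\int_{\ox}e^n=\frac1{\pi^n}\Bigl|\int_{UM}\alpha\wedge
(d\alpha)^{n-1}\Bigr|=\frac{(n-1)!\,|S^{n-1}|}{\pi^n}\,\Vol(M).$$
We have $V(n,k)=\pi^{n/2}\,\Gamma(\frac k2)/\Gamma(\frac{n+k}2)$. So the
theorem amounts to
\begin{equation}\label{goal}
\int_{\ox}e^n\geq
\begin{cases}
\binom{2m}{m}&\text{if }k=2,\\[2pt]
\frac1{2m+1}\binom{4m}{2m}&\text{if }k=4,\\[2pt]
78&\text{if }k=8.
\end{cases}
\end{equation}
Cohomology has integer coefficients unless we say otherwise.

\begin{lemma}
The class $x$ extends to a class $\tx\in H^k(\ox)$. The monomials
$e^i\tx^j$ form a $\Z$-basis of $H^*(\ox)$ in degrees $\leq n$, and of
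$H^*(G)$ in degrees $\leq n-1$.
\end{lemma}
\pf Since $\chi(M)=m+1\neq0$, the Gysin sequence of $UM\to M$ gives
$H^j(UM)=H^j(M)$ for $j\leq n-1$. The Gysin sequence of $UM\to G$ then
shows inductively that, in this range, $G$ has no odd cohomology and
$$0\to H^{j-2}(G)\stackrel{e}{\to}H^j(G)\to H^j(M)\to0$$
is exact. As $\ox\setminus M$ is a disc bundle over $G$, we have
$H^j(\ox,M)=H^{j-2}(G)$. So for $j\leq n$ the sequence
$$0\to H^{j-2}(G)\to H^j(\ox)\to H^j(M)\to0$$
is exact, and its first map sends $\varphi|_G$ to $e\varphi$. This gives
$\tx$. The two maps $UM\to G\subset\ox$ and $UM\to M\subset\ox$ are
homotopic, so $\tx|_G$ maps to $x$ in the first sequence. The lemma follows
from the two sequences.\eop

The space $\ox$ is obtained from $(UM\times\overline{\D})/S^1$ by
identifying the boundary point $[v,e^{2it}]$ with $\gamma_v(t)\in M$. Let
$Y$ be obtained in the same way from $(\Sigma\times\overline{\D})/S^1$,
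where $\Sigma$ is as in lemma 2. The projection $\rho:Y\to\ox$ is the
identity over $M$, and an $S^{k-2}$-bundle over $\ox\setminus M$. Let
$\iota:Y\to Y$ be the antipodal map of the fibres. By lemma 2(2),
$$f[\nu,re^{2it}]:=F(\nu,r)(t)$$
is a well defined retraction $f:Y\to M$. We put
$$x_+:=f^*x,\qquad x_-:=\iota^*x_+,\qquad
h_j:=\sum_{i=0}^jx_+^ix_-^{j-i}.$$
Since $x_+$ and $x_-$ are pulled back from $M$,
\begin{equation}\label{nil}
x_+^{m+1}=x_-^{m+1}=0 .
\end{equation}

\begin{lemma}
\begin{enumerate}
\item The map $\rho^*$ is injective with any coefficients. We use it to
regard $H^*(\ox)$ as a subring of $H^*(Y)$.
\item The classes $s:=x_++x_-$ and $p:=x_+x_-$, and hence all the $h_j$,
lie in $H^*(\ox)$.
\item We have $e\,h_m=e\,h_{m+1}=0$.
\end{enumerate}
\end{lemma}
\pf The restrictions $H^*(\ox)\to H^*(M)$ and $H^*(Y)\to H^*(M)$ are onto,
so the relative groups inject into the absolute ones. The class
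$\eta:=x_+-\rho^*\tx$ vanishes on $M$. Under the Thom isomorphism
$H^*(Y,M)=H^{*-2}(\Sigma/S^1)$ it corresponds to a class $\eta_0$ of degree
$k-2$.

The integral of $\eta_0$ over a fibre of $\Sigma/S^1\to G$ is the value of
$\eta$ on the join $\Sigma_v*S^1$. The map of this join to $\ox$ factors
through a disc, so $\rho^*\tx$ vanishes on it. By lemma 2(3) the integral
is $\pm1$.

By the Leray--Hirsch theorem, every class on $Y$, with any coefficients, is
therefore uniquely of the form
$$\rho^*\varphi+\beta\eta,\qquad\varphi\in H^*(\ox),\quad\beta\in H^*(G).$$
Here $(\rho^*\varphi)\eta=(\varphi|_G)\eta$. This proves (1).

As $k-2$ is even, $\iota$ reverses the fibre integral, and so it changes
the sign of $\beta$. The classes $s$ and $p$ are invariant under $\iota$.
Their components $\beta$ lie in $H^0(G)$ and $H^k(G)$, which are torsion
free by lemma 3. This proves (2).

By (\ref{nil}), $0=x_+^{m+1}=h_mx_+-p\,h_{m-1}$. The component $\beta$ of
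this equation says that $h_m|_G=0$, so $e\,h_m=0$. Finally
$h_{m+1}=x_+h_m$ by (\ref{nil}), so $e\,h_{m+1}=0$.\eop

\noindent{\bf Proof of (\ref{goal}) for $k=2$:} Since $UM$ is simply
connected, so is $G$, and the double covering $\Sigma/S^1\to G$ is trivial.
Thus $Y$ consists of two copies of $\ox$ glued along $M$. On them $\eta$
restricts to integer multiples of $e$. These differ by $\pm e$, because the
fibre integral of $\eta_0$ is $\pm1$. So on either copy $x_+-x_-=\pm e$,
and (\ref{nil}) gives
$$\int_{\ox}e^{2m}=(-1)^m\binom{2m}{m}\int_{\ox}p^m.$$
The left side is positive and the last integral is an integer. This proves
(\ref{goal}) for $k=2$.\eop

Now let $k=4$ or $8$, and put $E:=e^{k/2}$. All integrals are over $\ox$.
Give $s$ and $p$ the weights $1$ and $2$. The ring
$\mathbb{Q}[s,p]/(h_m,h_{m+1})$ is the cohomology ring of the Grassmannian
of planes in $\C^{m+1}$. It vanishes in weights $>2m-2$. In it, a
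polynomial $\varphi$ of weight $2m-2$ equals
$\langle\varphi\rangle\,p^{m-1}$, where $\langle\varphi\rangle$ is found by
writing $s=y_1+y_2$, $p=y_1y_2$ and subtracting the coefficient of
$y_1^my_2^{m-2}$ from that of $y_1^{m-1}y_2^{m-1}$. In particular
$$\langle h_{m-1}^2\rangle=1,\qquad
\langle s^{2i}p^{m-1-i}\rangle=\binom{2i}{i}-\binom{2i}{i+1}>0 .$$
Put $\mu:=\int E^2p^{m-1}\in\Z$. By lemma 4(3),
\begin{equation}\label{rule}
\begin{aligned}
\int E\,\varphi(s,p)&=0&&\text{if $\varphi$ has weight $2m-1$},\\
\int E^2\varphi(s,p)&=\mu\langle\varphi\rangle&&
\text{if $\varphi$ has weight $2m-2$}.
\end{aligned}
\end{equation}

\begin{lemma}
We have $\mu=2$, and there is an odd integer $b$ such that
\begin{equation}\label{quad}
(E-bs)^2=(b^2-1)s^2+4p .
\end{equation}
If $k=8$, then $b$ is divisible by $3$.
\end{lemma}
\pf The classes $s$ and $p$ restrict to $2x$ and $x^2$ on $M$. By lemma 3
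there are integers $a_1,a_2,a_3$ with
$$s=2\tx+a_1E,\qquad p=\tx^2+a_2E\tx+a_3E^2 .$$
Therefore
\begin{equation}\label{disc}
s^2-4p=aE^2+2bEs,
\end{equation}
where $b=a_1-a_2$ and $a=-a_1^2+2a_1a_2-4a_3$.

By lemma 3, the primitive cohomology of the K\"ahler manifold $\ox$ has
dimension one in the degrees $0,k,\ldots,mk$ and vanishes in the other
degrees. Each of these lines has Hodge type $(l,l)$, and $l$ is even
because $4$ divides $k$. By the Hodge--Riemann relations, the intersection
form on $H^n(\ox,\R)$ is positive definite. As $Eh_{m-1}\neq0$ by lemma 3,
we get
$$\mu=\int(Eh_{m-1})^2>0 .$$

Orient $M$ so that $\int_Mx^m=1$, and let $[M]\in H^n(\ox)$ be its dual
class. Both $[M]$ and $h_m$ are orthogonal to $eH^{n-2}(\ox,\R)$, which is
a hyperplane by lemma 3. So they are proportional. Since
$h_m|_M=(m+1)x^m$, we have $\int h_m[M]=m+1$. The normal bundle of $M$ is
isomorphic to $TM$, so $\int[M]^2=\pm\chi(M)$, and by definiteness this is
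also $m+1$. Hence $h_m=[M]$ and $\int h_m^2=m+1$. But $h_m^2=(m+1)p^m$ by
(\ref{nil}). Thus $\int p^m=1$.

Again by (\ref{nil}), $(s^2-4p)p^{m-1}=(x_+-x_-)^2p^{m-1}=-2p^m$. We
multiply (\ref{disc}) by $p^{m-1}$ and use (\ref{rule}) to get
$$a\mu=-2 .$$
The integer $a$ is odd if $a_1$ is odd, and divisible by $4$ if $a_1$ is
even. Since $\mu>0$, it follows that $a=-1$, $\mu=2$ and $a_1$ is odd.
Reducing $a=-1$ modulo $4$ shows that $a_2$ is even, so $b$ is odd.
Equation (\ref{disc}) now becomes (\ref{quad}).

Let $k=8$ and $m=2$, and let $\mathcal{P}^1$ be the first Steenrod power
modulo $3$. It is a derivation of degree $4$. Since $H^{12}(M,\Z_3)=0$, it
kills $x_\pm$. By lemma 4(1) it kills $s$ and $p$ in $H^*(\ox,\Z_3)$. Also
$\mathcal{P}^1E=4e^6=e^2E$. Applying $\mathcal{P}^1$ to (\ref{quad}) gives
$(E-bs)e^2E=0$ modulo $3$. Multiplying by $e^2s$, we get
$$\int E^3s-b\int E^2s^2\equiv0\pmod 3 .$$
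By (\ref{rule}) and (\ref{disc}), $\int E^2s^2=2$ and $\int E^3s=4b$. Hence
$3$ divides $2b$.\eop

\noindent{\bf Proof of (\ref{goal}) for $k=4$ and $8$:} Expand
$E^{2m-1}=(bs+(E-bs))^{2m-1}$ by the binomial theorem, and use
(\ref{quad}) and (\ref{rule}). This gives
\begin{equation}\label{sum}
\int e^n=\int E^{2m}=2\sum_{i=0}^{m-1}\binom{2m-1}{2i+1}
\Bigl\langle(bs)^{2m-2-2i}\bigl((b^2-1)s^2+4p\bigr)^i\Bigr\rangle .
\end{equation}
For $m=2$ this equals $8b^2+6$. If $k=8$, then $|b|\geq3$, and so
$\int e^n\geq78$.

Let $k=4$. Since $b^2\geq1$ and all the numbers
$\langle s^{2i}p^{m-1-i}\rangle$ are positive, the right side of
(\ref{sum}) is at least its value for $b=1$. That value is
\begin{eqnarray*}
\Bigl\langle\frac{(\sqrt{y_1}+\sqrt{y_2})^{4m-2}
-(\sqrt{y_1}-\sqrt{y_2})^{4m-2}}{2\sqrt{y_1y_2}}\Bigr\rangle
&=&\binom{4m-2}{2m-1}-\binom{4m-2}{2m+1}\\
&=&\frac1{2m+1}\binom{4m}{2m}.
\end{eqnarray*}
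This establishes (\ref{goal}) and with it theorem 3.\eop

\section{Proof of theorem 4}
If $M$ is simply connected, theorem 3 shows that equality holds in
theorem 2, and we are done.

Otherwise let $\widetilde M$ be the universal covering. For each
$v\in U\widetilde M$ there is a unique deck transformation $\delta$ with
$\phi_\pi v=d\delta(v)$. Since $U\widetilde M$ is connected, $\delta$ does
not depend on $v$. Replacing $v$ by $-v$ gives $\phi_{-\pi}=d\delta$, so
$\delta^2=Id$.

As $M$ is compact, every nontrivial deck transformation translates some
geodesic of $\widetilde M$. The length of the translation is a multiple of
$\pi$, so the transformation is a power of $\delta$. Hence the deck group
is $\{Id,\delta\}$, with $\delta\neq Id$.

Thus $\widetilde M$ is a simply connected Zoll manifold of period $2\pi$,
and the entire Grauert tube lifts to it. By the first case, after
rescaling, it is a compact rank-1 symmetric space. All geodesics from a
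point $o$ meet at $\delta(o)$ after half a period. So $\widetilde M$ is a
round sphere, $\delta$ is the antipodal map, and $M$ is the standard
$\R P^n$.\eop

\noindent{\bf Concluding Remarks:}
\begin{enumerate}
\item Formula (\ref{density}) was suggested by the volume element of a tube
in a round sphere, and (\ref{bound}) by the estimate of Heintze and Karcher
\cite{HK}. If $M$ were the base of a Riemannian submersion from
$S^{n+k-1}$, then $u$ would be the volume of the fibres and the
$\lambda_j$ would be their principal curvatures. The proof needs no such
submersion, which is why it applies to the Cayley plane.
\item On $S^n$ with $n\geq4$ it is enough to assume in theorem 4 that all
geodesics are closed, since they then have a common least period
\cite{RW}.
\end{enumerate}

\noindent{\bf Question:} Is there a finite $R(n)$ such that theorem 4 still
holds when the adapted complex structure is only assumed to exist on
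$\{\tau<R(n)\}$? Our construction of $u$ needs the whole tube.

\end{document}
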